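\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{\sf\bf Universality for Essential Enhancements\\ of Two-Dimensional Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An essential enhancement lowers the critical point of Bernoulli percolation, and Camia left open whether it also changes the critical behavior. We prove that, on the triangular lattice, a monotonic enhancement activated with small enough probability does not. At the new critical point the enhanced process converges, after a linear change of coordinates, to the scaling limit of critical percolation, and the exponents $\beta$, $\gamma$, $\nu$ and $\eta$ keep their values. No symmetry is required of the enhancement. These results come from a general stability theorem: once one parameter is tuned, the universality class of critical percolation is open among periodic planar models with finite range of dependence. This theorem assumes neither self-duality, nor rotational symmetry, nor positive association.
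\end{abstract}

\section{Introduction}

The renormalization group explains universality by a picture in which critical models flow, under rescaling, to a common fixed point. For planar percolation it predicts that a local perturbation has three kinds of components. One component is relevant, and moves the critical point. Two are marginal, and deform the scaling limit by a linear map. All the others are irrelevant. Universality up to a linear map was conjectured in this form, and tested numerically, by Langlands, Pouliot and Saint-Aubin~\cite{lps}. In this paper we prove it in a neighborhood of the fixed point.

Enhancement percolation, introduced by Aizenman and Grimmett~\cite{ag}, is a natural setting for the question. One starts from Bernoulli percolation and opens further sites by a local rule, activated at each site with probability $s$. A rule that can create a doubly infinite induced path is called essential, and such a rule lowers the critical point (see~\cite{ag}, and~\cite{bbr} for a correction). Camia~\cite{camia} showed that, in two dimensions, a monotonic enhancement which is not essential preserves the critical point, the critical exponents and the scaling limit. His proof couples the enhanced process to the original one. That coupling is of no help once the critical point moves, and he left the essential case open.

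The earlier proofs of Cardy's formula rest on exact structure. Smirnov's proof for the triangular lattice~\cite{smirnov} and its extension by Chayes and Lei~\cite{cl} use color switching. The models of~\cite{cns,camia} are coupled to Bernoulli percolation. Universality up to a linear map is known among isoradial models, through the star-triangle transformation~\cite{dkkmo,hm}. Recent preprints announce Cardy's formula for two self-dual models, Voronoi percolation~\cite{openai} and bond percolation on $\Z^2$ (see the account in~\cite{adps}), and Feng~\cite{feng} outlines an approach to the high-temperature Ising model. We do not use these preprints. A general enhancement has no color symmetry, no duality and no rotational symmetry, and its critical point is not known explicitly.

We show that every monotonic enhancement of site percolation on the triangular lattice is, for small $s$, in the universality class of Bernoulli percolation. More generally, the set of values of $s$ with this property is open. We do not prove that it contains all $s$, and our bound on $s$ is not explicit. In particular, the paper does not settle the case of site percolation on $\Z^2$.

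Our starting point is an interpolation idea found in the work of Benjamini and Schramm~\cite{bs} and Beffara~\cite{beffara}. Russo's formula writes the derivative of a crossing probability at scale $n$ as a sum of $n^2$ local terms. Each term has natural size $n^{-5/4}$, and one needs it to be much smaller than $n^{-2}$. Ratio limit theorems~\cite{gps,dglz} cancel the leading order, but gain only a small power. We show that exactly three modes decay like $n^{-2}$ or more slowly, and that this remains true for models close to the fixed point.

The two marginal modes are the main difficulty. Without symmetry they cannot be avoided, and estimates at each scale do not prevent the linear map from drifting as the scale grows. We therefore join the given model, by a path of finite-range models, to percolation in a random conformal structure, whose limit is known from homogenization. Along the path the three slow modes are cancelled by counterterms, a device familiar from the constructive renormalization of Ising models~\cite{ggm}. A degree argument then shows that the counterterms can be made to vanish at the end of the path.

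Section~\ref{preview} states the results for enhancements. Section~\ref{models} introduces general models and the basic tools, and Section~\ref{more} states the stability theorem. Section~\ref{renorm} contains the renormalization estimate, and Sections~\ref{proof-general} and~\ref{proof-enh} prove the theorems. An expansion of four-arm probabilities is derived in Appendix~\ref{app}.

\section{Preview of the Universality Results}\label{preview}

\subsection{Monotonic Enhancements}

Let $\omega$ be the set of open sites in Bernoulli site percolation with density $p$ on the triangular lattice $\T$. An {\bf enhancement} assigns to $\omega$ a set $\phi_o(\omega)$ of sites within a fixed distance of the origin, and looks only at the sites within that distance. It is {\bf monotonic} if $\phi_o(\omega)$ increases with $\omega$. Each translate $\phi_x$ of the rule is activated independently with probability $s$. The enhanced configuration is the union of $\omega$ and of the sets $\phi_x(\omega)$ for the activated $x$.

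For the enhanced process we write $\theta(p,s)$ for the percolation probability, $p_c(s)$ for the critical point, $\tau_{p,s}(x)$ for the probability that $x$ is connected to the origin, and $\chi(p,s)$ for the mean cluster size. The correlation length $\xi(p,s)$ is the inverse of the exponential decay rate of $\tau_{p,s}$ along any fixed lattice direction.

\subsection{Cardy's Formula and the Scaling Limit}

We say that a model is in the {\bf percolation class} if, for some invertible linear map $A$, its image under $\delta A$ converges as $\delta\to0$ to the scaling limit of critical site percolation on $\T$. The precise meaning is given in Definition~\ref{conv}. It implies joint convergence of the crossing events of finitely many quadrilaterals, hence convergence in the space of Schramm and Smirnov~\cite{ss}. In particular, the probability of crossing a dilated quadrilateral $Q/\delta$ tends to Cardy's formula for $A(Q)$.

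\begin{theorem}\label{limit}
Fix a monotonic enhancement on $\T$. Let $\mathcal U$ be the set of $s\in[0,1]$ such that $p_c(s)>0$ and the enhanced process at $p_c(s)$ is in the percolation class. Then $\mathcal U$ is open in $[0,1]$. In particular, it contains an interval $[0,s_0)$ with $s_0>0$.
\end{theorem}

\subsection{Critical Exponents}

The exponents are those of independent percolation~\cite{sw,lsw}.

\begin{theorem}\label{exponents}
Let $s\in\mathcal U$ and $p_c=p_c(s)$. Then
\begin{align*}
\theta(p,s)&=(p-p_c)^{5/36+o(1)} &&\text{as }p\downarrow p_c,\\
\chi(p,s)&=(p_c-p)^{-43/18+o(1)} &&\text{as }p\uparrow p_c,\\
\xi(p,s)&=(p_c-p)^{-4/3+o(1)} &&\text{as }p\uparrow p_c,\\
\tau_{p_c,s}(x)&=|x|^{-5/24+o(1)} &&\text{as }|x|\to\infty.
\end{align*}
\end{theorem}

\section{Finite-Range Models}\label{models}

\subsection{Colorings and Some Notation}

A {\bf coloring} is a partition of the plane into blue and yellow regions by a locally finite family of disjoint piecewise smooth curves, the {\bf interfaces}. A site configuration on $\delta\T$ is a coloring by hexagons, with open sites blue. We write $\T_\delta$ for the critical one. Accidental tangencies in the constructions below are removed by infinitesimal displacements.

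Let $B(z,r)$ be the square of center $z$ and side $2r$, and let $B_r=B(0,r)$. Let $\Lambda=\Z+i\sqrt3\,\Z$, which is a sublattice of $\T$. The {\bf tiles} are the $1\times\sqrt3$ rectangles centered at the points of $\Lambda$. A {\bf model} is a coloring which is a $\Lambda$-equivariant function of i.i.d.\ variables $(\sigma_x)_{x\in\Lambda}$, such that the coloring of $B(z,1)$ is determined by the variables in $B(z,r_0)$. We fix $r_0=10$. A family of models is {\bf continuous} if the function is fixed and the law of $\sigma_0$ varies continuously in total variation. A model is {\bf supercritical} ({\bf subcritical}) if the probability of a blue left-right crossing of $B_n$ tends to $1$ (to $0$).

A {\bf connection event} states that two disjoint polygonal sets are joined by a path of a given color inside a bounded polygonal domain, which need not be simply connected. A {\bf connection test} is a Boolean combination of finitely many connection events. There are also four kinds of {\bf arm tests}. For $j=2,4,6$, the event $A_j(z,r,R)$ states that at least $j$ arcs of interfaces cross the annulus $B(z,R)\setminus B(z,r)$. The event $A^+(z,r,R)$ states that at least two arcs cross the part of this annulus on one side of a given line through $z$. The dilation of a test $F$ by a factor $n$ is written $nF$.

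\subsection{Critical Percolation}

We use the following known facts about $\T_\delta$.

\smallskip\noindent{\bf (P1)} The probability of a connection test $F$ converges, as $\delta\to0$, to a limit $P_\infty(F)$. The limit is defined also for homeomorphic images of tests. It is invariant under homeomorphisms that are conformal in the domains involved, and continuous under uniformly small deformations. In doubly connected domains with a bounded number of marked boundary points, convergence also holds along sequences of domains that converge in the Carath\'eodory sense. Crossing probabilities of quadrilaterals are given by Cardy's formula, and the exploration path converges to $\mathrm{SLE}_6$. These are the theorems of Smirnov~\cite{smirnov} and Camia and Newman~\cite{cn1,cn2}, combined with the usual Russo--Seymour--Welsh (RSW) continuity estimates; see~\cite{ss} and~\cite[Section 2]{gps}.

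\smallskip\noindent{\bf (P2)} For $\delta\le r\le R$ and $\eps>0$, the events $A_2,A_4,A_6$ have probability at most $C_\eps(r/R)^{\alpha-\eps}$, with $\alpha=1/4$, $5/4$, $35/12$ respectively. A half-annulus is crossed by one interface with probability at most $Cr/R$, and by two with probability at most $C(r/R)^2$. The probability of $A_4$ is at least $c_\eps(r/R)^{5/4+\eps}$, and it changes by a bounded factor if the four arms are extended to prescribed, well separated landing zones. The one-arm exponent is $5/48$. See~\cite{sw,lsw,nolin}.

\smallskip For perturbed models the following weaker bounds will suffice:
\begin{equation}\label{arms}
P(A(z,r,R))\le C_0(r/R)^{\alpha_A},\quad
\alpha_A=\tfrac15,\ \tfrac65,\ \tfrac52,\ \tfrac32\ \text{ for }A=A_2,A_4,A_6,A^+.
\end{equation}

\begin{definition}\label{conv}
Random colorings $\omega_k$ converge to critical percolation, written $\omega_k\Rightarrow\omega_\infty$, if the following two conditions hold.
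\begin{enumerate}
\item[(i)] $P(\omega_k\in F)\to P_\infty(F)$ for every connection test $F$.
\item[(ii)] For every segment $J$ and every $r>0$, the probability that $A^+(z,\eps,r)$ occurs on either side of $J$ for some $z\in J$ tends to $0$ as $k\to\infty$ and then $\eps\to0$.
\end{enumerate}
A coloring $\omega$ is in the percolation class if $\delta A(\omega)\Rightarrow\omega_\infty$ as $\delta\to0$, for some invertible linear map $A$.
\end{definition}

Condition (ii) excludes thin bundles of parallel interfaces, which connection tests cannot detect. It follows from the bound on $A^+$ in~\eqref{arms}. Conversely, it yields all the arm bounds. For a quasiconformal map $\Psi$, we write $\Psi^{-1}(\omega_\infty)$ for the limit in which $F$ has probability $P_\infty(\Psi(F))$.

\begin{lemma}\label{certificate}
Suppose that the connection tests of $\omega_k$ converge to those of $\Psi^{-1}(\omega_\infty)$, and that (ii) holds on the sides of a rectangle lying between $B(z,r)$ and $B(z,2r)$. Then, for each kind of arm test,
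\[
\limsup_k P(\omega_k\in A(z,r,R))\le\limsup_{\delta\to0}P(\Psi^{-1}(\T_\delta)\in A(z,2r,R)).
\]
\end{lemma}

\begin{proof}
Take the rectangle as the inner boundary of the annulus. The event $A_2$ says that both colors cross, so it is a connection test. The other events say that a certain number $j\ge2$ of distinct clusters of one color, say blue, cross. Cut the inner boundary into arcs of length $\eps$. Let $A^*$ be the connection test stating that $j$ of these arcs are joined in blue to the outer boundary, and that no two of them are joined to each other. Then $A^*\subset A$.

Suppose that $A\setminus A^*$ occurs, and choose an arc touched by each crossing cluster. Two chosen arcs are equal or joined by a blue path. If they are within distance $r'$, two crossing interfaces start within distance $r'+2\eps$ of each other. Otherwise, a yellow crossing that separates the two clusters must start in one of the two arcs, between a blue crossing and the blue path. Then two interfaces go from that arc to distance of order $r'$. By (ii), both cases have vanishing probability as $\eps\to0$ and then $r'\to0$. The corners of the rectangle can be ignored, since both colors are unlikely to come close to a given point.
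\end{proof}

Up to a factor $2$ in the radii, finitely many arm tests control all centers in a bounded set and all half-planes. Hence the resulting bounds are uniform in both. It follows that $\omega_k\Rightarrow\omega_\infty$ is preserved by linear maps that tend to the identity.

\subsection{Coating}

We need to cut a coloring along a curve and continue it with a different one. The cut will be made after following the interfaces for a short distance, in the spirit of the gluing argument of~\cite{ss}.

Let $\Gamma$ be a finite union of disjoint rectilinear Jordan curves bounding a region, which we call the {\bf free side}. Let $\Gamma'$ run parallel to $\Gamma$, at distance $\rho$ on the free side, and call the strip between them the {\bf corridor}. Given a coloring $\omega$, follow each interface from $\Gamma$ into the corridor until it returns to $\Gamma$ or reaches $\Gamma'$. We call these arcs {\bf pieces} and their endpoints on $\Gamma'$ {\bf tips}. Let $E$ be the union of $\Gamma$ and the pieces. Seen from a component of the free side minus $E$, the color next to the boundary changes only at tips. A maximal boundary arc of one color is a {\bf wall}. Next to each wall runs a path of $\omega$ of that color, its {\bf collar}.

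Fix a $\Lambda$-periodic brick-wall tiling by cells of diameter at most $\eps/10$. Let $\mathcal N$ be the union of the cells within distance $\eps$ of $E$. We recolor the free part of $\mathcal N$. A point of a cell that meets $E$ gets the color of the side of $E$ facing it at its nearest point. Every other cell of $\mathcal N$ gets the color that this rule gives to its center. The result is the {\bf coated} coloring. Each coated point is joined to a wall of its own color by a path of diameter at most $2\eps$ that avoids $E$. Moreover, $\partial\mathcal N$ is a colored polygon from a finite list, and its distance from $E$ is at least $\eps$.

\begin{lemma}\label{coat}
Fix $\Gamma,\rho,r$ and $C_0$. Suppose that, on the free side, $\omega$ agrees with a coloring that satisfies~\eqref{arms} near the corridor for all inner radii at least $\eps$. The following holds with probability tending to $1$ as $\eps\to0$, uniformly over such $\omega$. Every monochromatic path of the coated coloring can be changed into a path of $\omega$ of the same color. The changes are made on the free side, within distance $r$ of the corridor, and move no point by more than $2(r+D)$, where $D$ is the largest diameter of a wall.
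\end{lemma}

\begin{proof}
Choose $\eps\ll r_2\ll r_1\ll\min(r,\rho)$. By union bounds, the following hold with high probability.
\begin{enumerate}
\item[(a)] The tips are at least $100r_1$ apart.
\item[(b)] The annulus with radii $3r_2$ and $r_1$ is crossed by at most one interface on the free side if its center is on $\Gamma$, and by at most two if its center is on $\Gamma'$.
\item[(c)] No annulus with radii $5\eps$ and $r_2/2$, lying on the free side near the corridor, is crossed by six interfaces.
\end{enumerate}
Here we used that the exponents of $A^+$ and $A_4$ exceed $1$ and that the exponent of $A_6$ exceeds $2$. The finitely many corners are handled by $A_2$.

First, no path of diameter at most $4r_1$ that avoids $E$ joins two different blue walls. Such a path would be a crosscut with at least two tips on each side. But the tips at distance more than $10r_1$ from it are all on one side, because they can be joined through the region beyond $\Gamma'$. By (a), at most one other tip exists.

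Second, let $z$ be a coated point whose wall $I$ is blue and ends at tips or is a whole boundary component surrounding the corridor. We claim that a blue path of $\omega$ on the free side, starting at $z$ and of diameter at least $3r_1$, is joined in blue to the collar of $I$ within distance $2r_1$ of $z$. If $z$ is within $r_2$ of $\Gamma$ or of a tip, this follows from (b), since two distinct blue clusters crossing the annulus would force too many interfaces. Otherwise, suppose that the path and the collar lie in different blue clusters of $B(z,r_2/2)$. Two distinct interfaces of this square separate the clusters, and both meet the short path from $z$ to $I$. That path avoids $E$, so both differ from the piece on which it ends. Three interfaces then pass within $2\eps$ of $z$, contrary to (c).

Now take a blue path of the coated coloring. It cannot cross a piece, so each of its portions on the free side lies in one component of the complement of $E$. If that component is contained in the corridor, it has a single wall, and we replace the portion by the collar. Otherwise, keep the uncoated stretches of diameter at least $3r_1$. Between two consecutive kept stretches all coated points have the same wall, by the first observation. Replace that part by the collar of this wall, attached to the kept stretches by the second observation. The ends of the portion are treated in the same way, and so are yellow paths.
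\end{proof}

If $r+D$ is small, a connection event for the coated coloring thus implies a slightly easier connection event for $\omega$. Its failure is witnessed by a separating system of paths of the other color, and so implies the failure of a slightly harder event for $\omega$. Suppose that, near the corridor, $\omega$ is a conformal image of $\T_\delta$. Then $D\to0$ in probability as $\rho\to0$, because RSW forbids long monochromatic paths in a narrow corridor. By the continuity in (P1), we obtain the following principle.
\begin{equation}\label{harmless}
\parbox{0.85\textwidth}{In the limit $\delta\to0$, $\eps\to0$, $\rho\to0$, taken in this order, the connection tests of $\omega$ converge to those of $\Psi^{-1}(\omega_\infty)$ if and only if those of the coated coloring do.}
\end{equation}

\subsection{A Sharp Threshold Estimate}

\begin{lemma}\label{sharp}
Consider a coloring of range $r_0$ built from independent variables $\sigma_x$. Let $f$ be the indicator of a blue crossing of a rectangle whose sides are comparable to $n$, and let $q=Ef$. Suppose that, for one of the colors, a path of that color goes from any given tile to distance $r\le n$ with probability at most $Cr^{-c}$. Then, for either color,
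\[
\sum_xP\bigl(f\text{ changes when }B(x,2r_0)\text{ is painted in that color}\bigr)\ge c'n^{c'}q(1-q).
\]
\end{lemma}

\begin{proof}
Determine $f$ by exploring the clusters of the color in the hypothesis that meet a uniformly chosen line across the rectangle. Each variable is examined with probability at most $Cn^{-c'}$. The inequality of~\cite{osss} gives
$q(1-q)\le Cn^{-c'}\sum_xP(\text{resampling }\sigma_x\text{ changes }f)$.
If resampling changes $f$, then painting changes $f$ in one of the two configurations.
\end{proof}

We also use the standard {\bf finite-size criterion} for finite-range models. If one color crosses $3n\times n$ and $n\times3n$ rectangles the long way with probability close enough to $1$, for some $n$ larger than the range, then this probability tends to $1$ at larger scales. That color then percolates, and the other has connectivities decaying like $e^{-c|x|/n}$.

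\section{More Universality Results}\label{more}

Theorem~\ref{limit} is a case of the following stability theorem.

\begin{theorem}\label{general}
For each $k$, let $(\omega^k_u)_{u\in[0,1]}$ be a continuous family of models. Suppose that $\omega^k_{u_k}\Rightarrow\omega_\infty$ for every sequence $(u_k)$. Suppose also that each $\omega^k_0$ is subcritical and each $\omega^k_1$ is supercritical. Then, for every large $k$, some $\omega^k_u$ is in the percolation class.
\end{theorem}

The hypothesis compares the models with critical percolation only on bounded windows. The conclusion holds for one fixed model, at all large scales.

\begin{remark}\rm
The theorem covers weak local rules that are not monotonic, or that close sites. It also covers site percolation on $\T$ in which the bonds of one direction are deleted with small probability, a deleted bond being drawn as a thin yellow slit. Deleting all of these bonds would give site percolation on $\Z^2$.
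\end{remark}

For the exponents we need a companion statement. To {\bf paint} a model with density $\lambda_0\in(-1,1)$ means to recolor each tile independently with probability $|\lambda_0|$, in blue if $\lambda_0>0$ and in yellow if $\lambda_0<0$.

\begin{proposition}\label{paint}
Let $\omega^k\Rightarrow\omega_\infty$ be a sequence of models. For large $k$ there are densities $\lambda_0^k\to0$ such that $\omega^k$, painted with density $\lambda_0^k$, is in the percolation class. For every connection test $F$, the painted models satisfy $\sup_{n\ge1}|P(nF)-P_\infty(F)|\to0$ as $k\to\infty$.
\end{proposition}

\section{Renormalization of a Local Perturbation}\label{renorm}

\subsection{Insertions}

Fix a model. An {\bf insertion} $V$ is the signed measure obtained from the law of $(\sigma_x)$ by replacing the law of $\sigma_0$ with a signed measure of total mass zero. We write $\|V\|$ for its total variation and $V_x$ for its translate. If the law of $\sigma_0$ depends smoothly on a parameter, the derivative of $P(F)$ is $\sum_xV_x(F)$, where $V$ comes from the derivative of that law.

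For $R\ge2r_0$, the {\bf state at radius $R$} consists of the variables outside $B_{R-r_0}$ and of the way in which the interfaces in $B_R$ pair their endpoints on $\partial B_R$. Set
\[
b(R)=\sup\{V(f):\ f\text{ is a function of the state at radius }R,\ |f|\le1\},
\]
and $b(R)=\|V\|$ for smaller $R$. This function is nonincreasing.

The pairing depends only on the variables in $B_{R+r_0}$, and $V$ vanishes on functions of the variables outside $B_{R-r_0}$. On states, $V$ is therefore a mixture, of total weight $b(R)/2$, of {\bf elementary differences}. In an elementary difference the variables in $B_{R+r_0}\setminus B_{R-r_0}$ are frozen, those further out have their usual law, and one takes the difference between two pairings.

Let $Q^R_\vartheta$ be the event of a blue left-right crossing of $B_{2R}$, rotated by the angle $\vartheta$. Define
\[
\ell(R)=\ell_V(R)=\bigl(V(Q_0^R),\,V(Q_{\pi/4}^R),\,V(Q_{\pi/2}^R)\bigr)\in\mathbb R^3 .
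\]
Then $|\ell(R)|\le2b(R)$. We will show that these three numbers control all the slow modes of $V$.

The input from the scaling limit is the next proposition, proved in Appendix~\ref{app}. Let $K\subset B_1$ be a filled polygon containing $0$, and let $D\supset B_L$ be a polygonal Jordan domain. The boundaries of $K$ and $D$ are divided into finitely many arcs of alternating colors. A planar pairing $\pi$ of the marked points of $K$, together with percolation in $D\setminus K$, induces a pairing of the marked points of $D$. Let $f$ be a function of the latter, with $|f|\le1$.

\begin{proposition}\label{expansion}
For any two pairings $\pi,\pi'$,
\[
E_\infty[f\mid\pi]-E_\infty[f\mid\pi']=a_0H_0+\re(a_2H_2)+O(L^{-17/8}).
\]
Here $a_0\in\mathbb R$ and $a_2\in\mathbb C$ depend only on $(K,\pi,\pi')$, while $H_0\in\mathbb R$ and $H_2\in\mathbb C$ depend only on $(D,f)$. They satisfy $|a_j|\le C$, $|H_0|\le CL^{-5/4}$ and $|H_2|\le CL^{-2}$. For the crossing event $Q^L_\vartheta$ one has $H_0=c_1L^{-5/4}$ and $H_2=c_2e^{2i\vartheta}L^{-2}$, with $c_1,c_2\ne0$. All constants are absolute.
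\end{proposition}

\subsection{One Step}

By (P2), we can fix a power of two $M$ such that, in the limit $\delta\to0$, every arm test with radii $4n$ and $Mn/2$ has probability at most $\frac14(2M)^{-\alpha_A}$. Let $n_0=4r_0$. A model satisfies the {\bf arm condition} up to scale $N$ if
\begin{equation}\label{armcond}
\sup P(A(z,n,Mn))<(2M)^{-\alpha_A}
\end{equation}
for all four kinds of arm tests and all dyadic $n\in[n_0,N]$. The supremum is over centers and half-planes. Since separated annuli are independent, this implies~\eqref{arms} for $n_0\le r\le R\le N$, with an absolute $C_0$.

\begin{lemma}\label{step}
There is a constant $C$ with the following property. For every large $L$ there are $R_0$, $\eps_0>0$ and a finite list $\mathcal F$ of connection tests such that the following holds for $R\ge R_0$. If a model satisfies the arm condition up to scale $LR$, and $|P(RF)-P_\infty(F)|<\eps_0$ for all $F\in\mathcal F$, then every insertion satisfies
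\begin{align}
b(LR)&\le C|\ell(LR)|+CL^{-17/8}b(R),\label{up}\\
|\ell(L^2R)|&\ge C^{-1}L^{-2}|\ell(LR)|-CL^{-2-17/8}b(R).\label{down}
\end{align}
\end{lemma}

\begin{proof}
Consider an elementary difference at radius $R$, and a function $f$ of the state at radius $LR$ with $|f|\le1$. Condition on the variables outside $B_{LR-r_0}$. The coloring between $\partial B_{R+2r_0}$ and $\partial B_{LR-2r_0}$ has its unconditioned law. Take this annulus as the free side, and coat both of its boundary curves with corridors of width $R$ and parameter $\eps R$. The cells are those of a fixed tiling, dilated by $R$.

We choose $\eps$, and then $R_0$, so that Lemma~\ref{coat} fails with probability at most $L^{-10}$ and $\eps R_0>n_0$. When it does not fail, every connection of either color between arcs of $\partial B_{LR}$ in the coated coloring is present in the original one. An additional connection of one color would destroy a connection of the other. So the two colorings induce the same pairing on $\partial B_{LR}$, and give the same value of $f$.

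Condition also on the variables within distance $r_0$ of the pieces and of the two curves. These determine the coating. The coloring of the uncoated part of the annulus is independent of them. This part is a colored polygonal set from a finite list, and $f$ depends on it only through finitely many connection events. We put in $\mathcal F$ all the tests that specify the outcome of these events, and choose $\eps_0$ so that replacing their probabilities by $P_\infty$ costs at most $L^{-10}$.

Under $P_\infty$, different components of the uncoated set are independent. One of them is an annulus $D\setminus K$, with $K\subset B_{3R}$ and $D\supset B_{LR/3}$. We absorb the others into the inner or the outer data. The inner data, namely $K$ and two pairings, are independent of the outer data, and the inner data do not depend on $f$. Apply Proposition~\ref{expansion} and average over both sets of data and over the elementary differences. We get numbers $a_0,a_2$, depending only on $V$ and $R$, such that
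\[
b(LR)\le C\bigl(|a_0|L^{-5/4}+|a_2|L^{-2}\bigr)+CL^{-17/8}b(R).
\]
For the events $Q_\vartheta^{rR}$ with $r=L,L^2$, we argue in the same way with the same inner coating and no outer coating. This gives
\[
V(Q_\vartheta^{rR})=c_1'a_0r^{-5/4}+\re(c_2'a_2e^{2i\vartheta})\,r^{-2}+O(r^{-17/8}b(R)),
\]
with nonzero constants $c'_1,c'_2$. Our three angles determine $a_0$ and $a_2$. Thus $|\ell(rR)|$ is comparable to $|a_0|r^{-5/4}+|a_2|r^{-2}$, up to an error $O(r^{-17/8}b(R))$. Both inequalities follow.
\end{proof}

\subsection{Iteration}

Fix a large $L$, with the corresponding $R_0,\eps_0,\mathcal F$. We may take $L$ and $R_0$ to be powers of two, and $\eps_0\le(2M)^{-5/2}$. A model is {\bf good up to scale $N$} if it satisfies the arm condition up to scale $N$, and $|P(nF)-P_\infty(F)|<\eps_0$ for all $F\in\mathcal F$ and all dyadic $n\in[n_0,N]$.

\begin{proposition}\label{irrelevant}
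Let $N=L^JR_0$. If the model is good up to scale $N$ and $\ell_V(N)=0$, then $b(r)\le C\|V\|\,r^{-2-1/32}$ for $1\le r\le N$. The constant does not depend on $N$ or on the model.
\end{proposition}

\begin{proof}
Write $b_j=b(L^jR_0)$ and $\ell_j=|\ell(L^jR_0)|$. Suppose that $\ell_{j+1}>L^{-33/16}b_j$ for some $j<J$. For large $L$, \eqref{up} gives $b_{j+1}\le2C\ell_{j+1}$, and~\eqref{down} gives $\ell_{j+2}\ge L^{-2}\ell_{j+1}/(2C)$. Hence $\ell_{j+2}>L^{-33/16}b_{j+1}$. By induction $\ell_J>0$, which is false. So $\ell_{j+1}\le L^{-33/16}b_j$ for all $j<J$, and~\eqref{up} yields $b_{j+1}\le L^{-2-1/32}b_j$.
\end{proof}

\begin{lemma}\label{sum}
Suppose that~\eqref{arms} holds for radii between $n_0$ and $n$, and that $b(r)\le Kr^{-\alpha}$ for $r\le n$, where $0<\alpha<11/5$. Then for every test $F$,
\[
\Bigl|\sum_xV_x(nF)\Bigr|\le C_FKn^{2-\alpha}.
\]
For arm tests, $C_F$ does not depend on the center or the half-plane.
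\end{lemma}

\begin{proof}
The test $nF$ is defined by finitely many segments. Call their endpoints and intersection points corners. Let $x$ be at distance about $d$ from the segments and about $D\ge d$ from the corners, with $d,D\ge1$ dyadic and at most $C_Fn$. There are at most $C_FdD$ such points. The test is a function of the state at radius $cd$ around $x$. By the decomposition into elementary differences, $|V_x(nF)|$ is at most $Cb(cd)$ times the probability that the coloring outside $B(x,Cd)$ leaves the test undecided.

In that case one of the constituent events is undecided. Between the radii $Cd$ and $cD$, this requires four interfaces to cross the annulus, or two to cross a half-annulus bordered by the nearest segment. Between the radii $CD$ and $cn$ it requires an interface to cross, since a monochromatic circuit would shield $x$. These requirements are independent. The sum is therefore at most
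\[
C_FK\sum_{d\le D}dD\,d^{-\alpha}(d/D)^{6/5}(D/n)^{1/5}
=C_FKn^{-1/5}\sum_{d\le D}d^{11/5-\alpha}\le C_F'Kn^{2-\alpha}.
\]
Radii between $n$ and $C_Fn$ affect only the constant.
\end{proof}

\section{Proof of the Stability Theorem}\label{proof-general}

\subsection{An Interpolating Family}

Let $\omega^k_u$ be as in Theorem~\ref{general}; we call it the {\bf base}. Fix a small absolute constant $\kappa>0$. For $\zeta\in\{\pm1,\pm i\}$, let $\psi_\zeta$ be a quasiconformal map of the plane whose Beltrami coefficient is $\kappa\zeta$ on $B_{1/20}$ and $0$ elsewhere. Coat $\psi_\zeta^{-1}(\T_\delta)$ along $\partial B_{1/10}$, with the free side outside, and keep only the coloring of $B_{1/10}\cup\mathcal N$. We call the result a {\bf leaf} of type $\zeta$. Its parameters $(\delta,\eps,\rho)$ run through a sequence indexed by $l$, with $1/\delta$ an integer and $\rho\le1/20$.

Each tile carries three labels. They specify whether it is selected, whether it has a leaf and of which type, and whether it is painted and in which color. A tile with a leaf always counts as selected. Given the labels, we build a coloring $Z$ in three steps.

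\begin{enumerate}
\item Take a copy $X$ of $\T_\delta$, and lay an independent leaf over it at the center of each tile that has one. Call the result $X^*$.
\item Enlarge each selected tile by $\rho_k$, and let $\Gamma$ be the boundary of their union, with the free side outside. Coat $X^*$ along $\Gamma$ with parameters $(\rho_k,\eps_k)$. Keep this coloring on the enlarged tiles and on $\mathcal N$, and use an independent copy of the base elsewhere.
\item Recolor the painted tiles.
\end{enumerate}

To make the second step local, we also stop any piece that gets to distance $1/10$ from its starting point. In a bounded window this happens with vanishing probability as $\rho_k\to0$. With i.i.d.\ labels, $Z$ is a model. Before painting, it equals $X^*$ if all tiles are selected, and the base if none is.

Let $\Psi$ be a quasiconformal map of the plane whose Beltrami coefficient $\mu$ is the sum of those of the leaves. Let $\mathcal L$ be the family of lines $\re z\in\Z+\frac14$ and $\operatorname{Im}z\in\sqrt3(\Z+\frac14)$.

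\begin{lemma}\label{accurate}
The parameters can be chosen so that the following hold for every assignment of labels.
\begin{enumerate}
\item[(a)] As $l\to\infty$, the connection tests of $X^*$ converge to those of $\Psi^{-1}(\omega_\infty)$.
\item[(b)] There are $l_k$ such that, as $k\to\infty$, uniformly in $u$ and $l\ge l_k$, the connection tests of $Z$ converge to those of $\Psi^{-1}(\omega_\infty)$ with the painted tiles recolored.
\end{enumerate}
In both cases, condition (ii) of Definition~\ref{conv} holds on the lines of $\mathcal L$.
\end{lemma}

\begin{proof}
A test sees only finitely many labels, so we may assume that finitely many tiles are selected. We use~\eqref{harmless} together with a replacement principle. Given the data revealed by a coating, a test is a function of finitely many connection events in the remaining polygonal region, and these events come from a finite list. So the coloring there may be replaced by any independent one with asymptotically the same connection tests in that region.

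(a) The map $\Psi$ is conformal off the leaves. We may therefore replace $X$ by $\Psi^{-1}(\T_\delta)$. Next, as an auxiliary step, coat along the square of radius $1/5$ around each leaf, with the free side inside. This leaves a polygon $U$ containing the leaf. Let $\psi$ be the translate of $\psi_\zeta$ used for that leaf; then $\Psi\circ\psi^{-1}$ is conformal on $\psi(U)$. The following four colorings have asymptotically the same connection tests in $U$:
\[
\text{the leaf over }\Psi^{-1}(\T_\delta),\quad\text{the leaf over }\psi^{-1}(\T_\delta),\quad\psi^{-1}(\T_\delta),\quad\Psi^{-1}(\T_\delta).
\]
The first and third comparisons use conformal invariance. The second is~\eqref{harmless}, because a leaf over an independent copy of $\psi^{-1}(\T_\delta)$ has the law of the coated copy. After these replacements we have a coated $\Psi^{-1}(\T_\delta)$, and~\eqref{harmless} applies again. We let $\delta$, then the parameters of the leaves, and then those of the auxiliary coating tend to zero. A diagonal sequence serves for a countable dense family of tests, and so for all tests by continuity.

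(b) For fixed $(\rho_k,\eps_k)$, the replacement principle allows us to substitute $X$ for the base as $k\to\infty$. Before painting, the result is the coated version of $X^*$, and we conclude by (a) and~\eqref{harmless}. It suffices to let $\rho_k$ and $\eps_k$ tend to zero slowly. Tests for a painted coloring are functions of connection events outside the painted tiles.

Finally, a segment on $\mathcal L$ avoids the leaves and meets the edges of tiles at finitely many points. Away from these points, the coloring near it is $X$, the base, or constant, and (ii) holds. Both colors are unlikely to come close to those points, by the convergence of connection tests.
\end{proof}

We now specify the law of the labels. Let $N=L^JR_0$ be large, and let $\langle x\rangle=\frac12(x+\sqrt{x^2+N^{-6}})$ be a smoothed positive part. The parameters are $t\in[0,1]$ and a small $\lambda=(\lambda_0,\lambda')$, where $\lambda'=\lambda_1+i\lambda_2$. The three labels are independent, with the following probabilities.
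\begin{itemize}
\item A tile is selected with probability $t$.
\item It has a leaf of type $1,-1,i,-i$ with probabilities $\langle\lambda_1\rangle,\langle-\lambda_1\rangle,\langle\lambda_2\rangle,\langle-\lambda_2\rangle$.
\item It is painted blue or yellow with probabilities $\langle\lambda_0\rangle,\langle-\lambda_0\rangle$.
\end{itemize}
The smoothing changes the probability of a test at scale at most $N$ by $O(1/N)$.

\subsection{The Limit Model}

Let $P^\lambda$ denote the probabilities for $\Psi^{-1}(\omega_\infty)$ with painted tiles, averaged over labels with unsmoothed probabilities. For fixed $\mu$ with $|\mu|\le\kappa$,
\begin{equation}\label{modulus}
P_\infty(\Psi(Q^n_\vartheta))=\tfrac12+c_0\re\bigl(e^{-2i\vartheta}\,\overline{\mu}^{\,\rm av}\bigr)+O\bigl(\overline{|\mu|^2}^{\,\rm av}\bigr),
\end{equation}
where the superscript denotes the average over the rotated square, and $c_0\ne0$ is absolute. Indeed, insert the two coordinate functions of the square in the Dirichlet principle. This bounds the conformal modulus of the image and its inverse from above, and the two bounds agree to first order in $\mu$. Cardy's formula is a smooth function of the modulus with nonzero derivative.

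\begin{lemma}\label{limitmodel}
Let $F$ be a connection test.
\begin{enumerate}
\item[(a)] For fixed $\lambda'$ there is a linear map $A$ such that $P^{(0,\lambda')}(nF)\to P_\infty(A(F))$ as $n\to\infty$.
\item[(b)] As $\lambda'\to0$, the maps $\Psi(n\,\cdot)$, normalized by similarities, tend to the identity in probability, uniformly in $n\ge1$. In particular, $\sup_{n\ge1}|P^{(0,\lambda')}(nF)-P_\infty(F)|\to0$.
\item[(c)] For fixed $\lambda_0>0$ ($\lambda_0<0$), $P^\lambda(Q_0^n)$ tends to $1$ (to $0$), uniformly in $\lambda'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If a Beltrami coefficient is bounded by $\kappa<1$ and is i.i.d.\ on the tiles, then the normalized maps $\Psi(n\,\cdot)$ converge locally uniformly in probability to a deterministic linear map. This is the homogenization theorem for random quasiconformal maps~\cite{arst,im}. It is also a case of stochastic homogenization for divergence form equations~\cite{jko}, applied to $\re\Psi$ and its flux. Now use (P1).

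(b) The mean of $|\mu|$ on each tile is $O(|\lambda'|)$. By compactness, a normalized quasiconformal map whose bounded coefficient is small in $L^1_{\rm loc}$ is close to the identity.

(c) Condition on the leaves. Since $\Psi$ distorts moduli by a bounded factor, the unpainted coloring $\Psi^{-1}(\T_\delta)$ satisfies uniform RSW bounds for small $\delta$. Blue paint only reduces yellow arms, so Lemma~\ref{sharp} applies. The square $B(x,2r_0)$ can be painted by changing boundedly many labels, one at a time. By Russo's formula, the crossing probability $q$ therefore satisfies
\begin{equation}\label{russo}
dq/d\lambda_0\ge c\lambda_0^{\,C}n^{c}\,q(1-q).
\end{equation}
Integrate from $\lambda_0/2$ to $\lambda_0$. Yellow paint is treated in the same way.
\end{proof}

\subsection{Cancelling the Slow Modes}

We work in the region $|\lambda_0|,|\lambda'|<\lambda_*$. The constants are chosen in the order
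\[
\kappa,\quad n_*,\quad n_1,\quad\lambda_*,\quad n_2,\quad k,\quad N,\quad l .
\]
Let $V^t,V^0,V^1,V^2$ be the insertions given by the derivatives in $t,\lambda_0,\lambda_1,\lambda_2$. Their norms are at most $2$. For $v\in\mathbb R^3$, put $V^v=\sum_iv_iV^i$.

\smallskip\noindent{\bf Step 1: the counterterms span the slow modes.} We claim that, for any fixed large $n$, if $\lambda_*$ is small and $k,N$ are large, then
\begin{equation}\label{span}
|\ell_{V^v}(n)|\ge c\kappa n^{-2}|v|,
\end{equation}
with $c$ absolute. With high probability, no tile other than the central one has a leaf or paint within distance $4n$. By Lemma~\ref{accurate}, we may thus compute in the limit model with a single modified tile.

The derivatives of $\langle\cdot\rangle$ at $x$ and $-x$ are positive and add up to $1$. So $V^1$ is a convex combination of adding a leaf of type $1$ and removing a leaf of type $-1$, and similarly for $V^2$ and $V^0$. By~\eqref{modulus},
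\[
\ell_{V^1}(n)=c'\kappa n^{-2}\bigl((1,0,-1)+O(\kappa)\bigr),\qquad
\ell_{V^2}(n)=c'\kappa n^{-2}\bigl((0,1,0)+O(\kappa)\bigr),
\]
with $c'\neq0$. By (P2), the three coordinates of $\ell_{V^0}(n)$ are positive, comparable to each other, and at least $n^{-3/2}$. After normalization the three vectors are uniformly independent for small $\kappa$, which proves~\eqref{span}.

\smallskip\noindent{\bf Step 2: the flow.} Suppose that $Z$ is good up to scale $N$, and that $V=aV^t+V^v$ satisfies $\ell_V(N)=0$. Proposition~\ref{irrelevant} gives
\[
|\ell_V(n_*)|\le Cn_*^{-2-1/32}(|a|+|v|).
\]
Fix $n_*$ so large that $Cn_*^{-1/32}\le c\kappa/2$. Comparing with~\eqref{span} at $n=n_*$, we find $|v|\le C_1|a|$, where $C_1$ depends only on $n_*$ and $\kappa$.

Taking $a=0$ shows that $v\mapsto\ell_{V^v}(N)$ is invertible. So there is a unique $v=v(t,\lambda,u)$ with $\ell_{V^t+V^v}(N)=0$, and $|v|\le C_1$. It is smooth in $(t,\lambda)$ and continuous in $u$, on the relatively open set of parameters where $Z$ is good up to scale $N$. We solve
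\[
d\lambda/dt=v(t,\lambda,u),\qquad\lambda(1)=(0,w),\qquad|w|\le\lambda_*/2,
\]
from $t=1$ downwards. By Proposition~\ref{irrelevant} and Lemma~\ref{sum}, along the solution every test satisfies
\begin{equation}\label{drift}
\bigl|P_{t,\lambda(t)}(nF)-P_{1,\lambda(1)}(nF)\bigr|\le C_Fn^{-1/32},\qquad n_0\le n\le N.
\end{equation}
The constant $C_F$ does not depend on $\lambda_*,k,N,l$ or $u$.

\smallskip\noindent{\bf Step 3: the flow reaches $t=0$.} Choose $n_1$ so that, for $n\ge n_1$, the right side of~\eqref{drift} is below $\eps_0/4$ for all the tests in the definition of goodness. Say that a scale is good with margin if the defining inequalities hold there with their right sides halved.

For small $\lambda_*$, leaves and paint are unlikely to occur at scales up to $n_1$. By Lemmas~\ref{accurate}(b) and~\ref{certificate}, these scales are then good with margin for all $t,\lambda,u$, once $k$ is large. At $t=1$ and $\lambda=(0,w)$, all scales up to $N$ are good with margin if $l$ is large. This follows from Lemmas~\ref{accurate}(a), \ref{limitmodel}(b) and~\ref{certificate}, apart from the $O(1/N)$ effect of smoothing. By~\eqref{drift}, goodness is never lost along the solution.

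It remains to confine $\lambda$. Let $q_\vartheta(\lambda)=P^\lambda(Q^{n_2}_\vartheta)$ for $\vartheta\in\{0,\frac\pi4,\frac\pi2,\frac{3\pi}4\}$. By~\eqref{drift} and Lemma~\ref{accurate},
\begin{equation}\label{pin}
|q_\vartheta(\lambda(t))-q_\vartheta(0,w)|\le\eps_1,
\end{equation}
where $\eps_1$ can be made as small as we wish by choosing $n_2$ and then $k,N$ large. Since $q_0(0,w)$ is close to $1/2$, Lemma~\ref{limitmodel}(c) and monotonicity in $\lambda_0$ give $|\lambda_0(t)|\le\lambda_*/2$ for large $n_2$.

Suppose that $\lambda_0(t)\ge0$; the other case is symmetric. Monotonicity and~\eqref{pin} give $q_\vartheta(0,\lambda'(t))\le q_\vartheta(0,w)+\eps_1$ for all four angles. Without paint, $q_\vartheta+q_{\vartheta+\pi/2}=1$, by duality and color symmetry. Hence
\[
|q_\vartheta(0,\lambda'(t))-q_\vartheta(0,w)|\le\eps_1 .
\]
Averaging~\eqref{modulus} over the leaves gives
\[
q_\vartheta(0,\lambda')=\tfrac12+c''\kappa\re(e^{-2i\vartheta}\lambda')+O(\kappa^2\lambda_*+\lambda_*/n_2),\qquad c''\ne0 .
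\]
Therefore
\begin{equation}\label{close}
|\lambda'(t)-w|\le C\bigl(\kappa\lambda_*+(\eps_1+1/n_2)/\kappa\bigr)\le\lambda_*/4,
\end{equation}
if $\kappa$ was chosen small enough. The solution thus exists on all of $[0,1]$, and depends continuously on $(w,u)$.

\subsection{Removing the Counterterms}

\begin{proof}[Proof of Theorem~\ref{general}]
Fix a large $k$. Consider the continuous map
\[
(w,u)\longmapsto(\lambda'(0),\lambda_0(0))
\]
on the cylinder $\{|w|\le\lambda_*/2\}\times[0,1]$. On its lateral surface, $\lambda'(0)$ has positive scalar product with $w$, by~\eqref{close}.

On the face $u=1$, we claim that $\lambda'(0)=0$ implies $\lambda_0(0)<0$ for large $N$. Otherwise the model at $t=0$ is, up to smoothing, the supercritical base with some extra blue tiles. At some large scale $n$, independent of $N$, it then crosses $Q_0^n$ with probability near $1$. This contradicts~\eqref{drift}. In the same way, on the face $u=0$, $\lambda'(0)=0$ implies $\lambda_0(0)>0$.

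Deform the last coordinate of the map linearly into $\frac12-u$, and then the first two into $w$. Neither homotopy vanishes on the boundary of the cylinder. So the map has nonzero degree, and it vanishes at some point $(w_N,u_N)$. For these parameters the model at $t=0$ is the base $\omega^k_{u_N}$, up to smoothing.

Let $N\to\infty$, with $l\to\infty$, along a subsequence on which $(w_N,u_N)\to(w,u)$. The probability of a fixed test is continuous in these parameters. From~\eqref{drift} and Lemma~\ref{accurate}(a) we obtain, for every connection test $F$ and all $n\ge n_0$,
\begin{equation}\label{final}
\bigl|P(\omega_u^k\in nF)-P^{(0,w)}(nF)\bigr|\le C_Fn^{-1/32}.
\end{equation}
By Lemma~\ref{limitmodel}(a), condition (i) of Definition~\ref{conv} holds for $\delta A(\omega^k_u)$. The inequalities~\eqref{armcond} pass to the limit in their weak form, at every scale. They give~\eqref{arms}, and so condition (ii).
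\end{proof}

\begin{proof}[Proof of Proposition~\ref{paint}]
Run the flow with a constant family. By~\eqref{close} and Brouwer's theorem, $\lambda'(0)=0$ for some $w$. The model at $t=0$ is then the base painted with density $\lambda_0(0)$. Passing to the limit as above gives~\eqref{final} and~\eqref{arms} for the base painted with some density $\lambda_0^k$, where $|\lambda_0^k|,|w|\le\lambda_*$.

The constant $\lambda_*$ can be taken arbitrarily small when $k$ is large, and $C_F$ does not depend on it. The uniform estimate follows for large $n$ from~\eqref{final} and Lemma~\ref{limitmodel}(b). For bounded $n$ it follows from $\omega^k\Rightarrow\omega_\infty$ and $\lambda^k_0\to0$.
\end{proof}

\section{Proofs of the Enhancement Percolation Results}\label{proof-enh}

The enhanced process is an increasing finite-range function of independent variables, so it satisfies the Harris inequality. Lemmas~\ref{sharp} and~\ref{sum} apply to it, with $\T$ or a linear image of $\T$ as the lattice of periods. Opening the sites of $\omega$ in a square, one at a time, eventually makes that square blue, and it only adds blue elsewhere. For the indicator $f$ of a blue crossing and any fixed $r$, Russo's formula therefore gives
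\begin{equation}\label{derivative}
\frac{d}{dp}Ef\ge c\sum_xP\bigl(f=0,\text{ but }f=1\text{ after }B(x,r)\text{ is painted blue}\bigr),
\end{equation}
where $c>0$ is locally uniform in $p\in(0,1)$.

\subsection{The Scaling Limit}

\begin{proof}[Proof of Theorem~\ref{limit}]
Suppose that the enhanced process with parameters $(p^*,s)$, $0<p^*<1$, is in the percolation class. It satisfies RSW bounds at large scales, so the one-arm probabilities of both colors decay polynomially. By monotonicity, this persists for yellow when $p>p^*$ and for blue when $p<p^*$. Lemma~\ref{sharp} and~\eqref{derivative} show that the finite-size criterion holds for blue at every $p>p^*$, and for yellow at every $p<p^*$. In particular $p^*=p_c(s)$.

Now let $s\in\mathcal U$, with linear map $A$. The lattice $k^{-1}A\T$ contains vectors within $O(1/k)$ of $1$ and of $i\sqrt3$. So there are linear maps $G_k$, tending to the identity, such that $k^{-1}G_kA\T$ contains $\Lambda$. For large $k$, the image of the enhanced process under $k^{-1}G_kA$ is a model, and at $(p_c(s),s)$ these models converge to critical percolation.

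Choose $\eps_k>0$ so small that changing $p$ and $s$ by at most $\eps_k$ changes the law in $B_k$ by at most $1/k$. At $p=p_c(s)\pm\eps_k$ the finite-size criteria hold, and they persist for all $s'$ close enough to $s$. Let $s_k$ be any such value with $|s_k-s|\le\eps_k$. Theorem~\ref{general} applies to the families $p\in[p_c(s)-\eps_k,p_c(s)+\eps_k]$ with activation probability $s_k$. Together with the first paragraph, it shows that $s_k\in\mathcal U$ for large $k$. As the $s_k$ were arbitrary, $\mathcal U$ contains a neighborhood of $s$. Finally, $0\in\mathcal U$ by (P1) and (P2).
\end{proof}

\subsection{The Critical Exponents}

\begin{proof}[Proof of Theorem~\ref{exponents}]
We use coordinates in which $A$ is the identity. Fix $\eps\in(0,1/10)$, and for $p$ near $p_c$ define $m$ by
\[
|p-p_c|=m^{-3/4-\eps}.
\]
Let $n(p)$ be the first large scale at which the finite-size criterion holds, for blue if $p>p_c$ and for yellow if $p<p_c$. We will show that the process looks critical up to scale $m$, and that $n(p)\le m^{1+C\eps}$ with $C$ independent of $\eps$.

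\smallskip\noindent{\bf Step 1: scales below $m$.} Replace the exponent of $A_4$ in~\eqref{armcond} by $5/4-\eps/2$. By Lemma~\ref{certificate} and (P2), the resulting condition holds at $p_c$ with margin, for a larger ratio $M$ and all scales above a constant. Move the parameter from $p_c$ towards $p$. As long as the condition holds up to scale $m$, the insertion for the derivative in $p$ satisfies $b(r)\le Cr^{-5/4+\eps/2}$, since it can change a pairing only in the presence of four interfaces. Lemma~\ref{sum} then bounds the derivative of any test at a scale $n\le m$ by $C_Fm^{3/4+\eps/2}$.

Since $|p-p_c|\,m^{3/4+\eps/2}\to0$, the condition is never lost. Uniformly in $n\le m$, the probability of $nF$ at $p$ differs from its value at $p_c$ by $o(1)$. In particular, the process at $p$, rescaled by $1/m$, converges to critical percolation as $p\to p_c$.

\smallskip\noindent{\bf Step 2: a lower bound on the derivative.} Suppose that, at some parameter, the connection tests in a suitable finite list are close to their limits at all scales between a constant and $n$. We claim that the crossing probability of $B_n$ then has derivative at least $cn^{3/4-\eps}$.

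We follow Kesten's gluing construction~\cite{kesten}. Attach four inner and four outer rectangular ports to an annulus of ratio $M'$, facing east, north, west and south. Require, in each direction, a path joining the far ends of the two ports. The path is to be blue for east and west and yellow for north and south, and may use only the annulus and the ports of its color. This is a connection test, with limiting probability at least $c(M')^{-5/4-\eps/2}$ by (P2).

Place such annuli around a point $x\in B_{n/2}$, at scales in geometric progression, with gaps of bounded ratio that make them independent. Crossings of rectangles join consecutive ports, join the outermost ports to the sides of $B_n$, and join the two innermost yellow ports to each other. These rectangles can be kept away from the annuli, with the blue ones away from the yellow ones. By the generalized Harris inequality~\cite[Lemma 13]{nolin}, they cost a constant factor per scale, independent of $M'$. For large $M'$, the event in~\eqref{derivative} thus has probability at least $cn^{-5/4-\eps}$ for a fixed $r$. Summing over $x$ proves the claim.

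\smallskip\noindent{\bf Step 3: scales above $m$.} Take $p>p_c$; the other case is the same with the colors exchanged. Rescale by $1/m$, and adjust the periods as in the proof of Theorem~\ref{limit}. By Step 1, Proposition~\ref{paint} applies along any sequence $p\to p_c$. It gives a density $\lambda_0$ for which the painted model is close to critical percolation at all scales. Since the unpainted model is supercritical, $\lambda_0<0$.

Suppose that $|\lambda_0|\le m^{-12\eps}$. Then painted tiles are unlikely within $Cm^{4\eps}$ tiles of the origin. So, in the original units, the connection tests at $p$ are close to their limits up to the scale $n=m^{1+4\eps}$. Each connection event is monotone in $p$, so the same holds for every parameter between $p_c$ and $p$. Step 2 gives
\[
1\ge c\,m^{-3/4-\eps}\,m^{(1+4\eps)(3/4-\eps)}=c\,m^{\eps-4\eps^2},
\]
which is false for large $m$.

Hence $|\lambda_0|>m^{-12\eps}$. The painted model satisfies uniform RSW bounds. Reduce the density of yellow paint from $|\lambda_0|$ to $|\lambda_0|/2$, and use Lemma~\ref{sharp} as in~\eqref{russo}. The finite-size criterion for blue then holds at a scale of $|\lambda_0|^{-C}$ tiles. Removing the remaining paint only helps, so $n(p)\le m^{1+C\eps}$.

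\smallskip\noindent{\bf Step 4: the exponents.} Let $\pi_p(r)$ be the probability of a blue path from the origin to distance $r$. By RSW, the Harris inequality and the independence of separated annuli, $\pi_p$ is quasi-multiplicative up to scale $m$. With Step 1 and (P2), this gives $\pi_p(r)=r^{-5/48+o(1)}$ for $r\le m$, as $r\to\infty$ and $p\to p_c$. At $p_c$ it holds for all $r$, and $\tau_{p_c,s}(x)$ is comparable to $\pi_{p_c}(|x|)^2$.

For $p>p_c$, blue satisfies RSW lower bounds at all scales. Together with the finite-size criterion, this gives
\[
c\,\pi_p(m)\,(m/n(p))^{C}\le\theta(p,s)\le\pi_p(m).
\]
For $p<p_c$, RSW at scale $m$ and the criterion at scale $n(p)$ give
\[
c\,\pi_p(|x|\wedge m)^2e^{-C|x|/m}\le\tau_{p,s}(x)\le C\,\pi_{p_c}(|x|\wedge n(p))^2e^{-c|x|/n(p)}.
\]
Up to factors $m^{O(\eps)}$, we conclude that $\theta$ is $m^{-5/48}$, $\xi$ is $m$, and $\chi$ is $m^{2-5/24}$. Letting $\eps\to0$ completes the proof.
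\end{proof}

\appendix
\section{The Four-Arm Expansion}\label{app}

In this appendix $\theta$ and $\varphi$ denote angles and $\tau$ a modulus. The link between multiple radial SLE and Dyson's Brownian motion is due to Cardy~\cite{cardy}. Zhan~\cite{zhan} obtained the leading term of a related two-curve probability. We need the next term, and an error of order higher than $2$.

Let $Q\ni0$ be a simply connected domain with four boundary arcs of alternating colors. Let $f$ map the unit disc onto $Q$, with $f(0)=0$ and $f'(0)=r_Q>0$. The marked points are $f(e^{i\theta_j})$, with $\theta_1<\dots<\theta_4<\theta_1+2\pi$ and the first arc blue. All our functions of $\theta$ are invariant under the relabeling $\theta\mapsto(\theta_3,\theta_4,\theta_1+2\pi,\theta_2+2\pi)$. Let $\bar\theta$ be the mean of the $\theta_j$, and let $d(\theta)$ be the smallest cyclic gap. Define
\[
h(\theta)=\prod_{j<k}\Bigl(\sin\frac{\theta_k-\theta_j}2\Bigr)^{1/3},\qquad
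H_0(Q)=r_Q^{-5/4}h(\theta),\qquad H_2(Q)=r_Q^{-2}h(\theta)e^{2i\bar\theta}.
\]
Let $K\subset Q$ be a filled continuum containing $0$, also with four alternating arcs. Its exterior map $k(z)=r_Kz+O(1)$ defines angles $\varphi$. Let $G(K,Q)$ be the limiting probability that all four interfaces starting on $\partial Q$ end on $\partial K$.

\begin{lemma}\label{four}
There are $a_0(K),a_2(K)$, with $|a_0|\le Cr_K^{5/4}$ and $|a_2|\le Cr_K^2$, such that
\[
G(K,Q)=a_0(K)H_0(Q)+\re\bigl(a_2(K)H_2(Q)\bigr)+O\bigl((r_K/r_Q)^{17/8}\bigr),
\]
uniformly in $K$ and $Q$.
\end{lemma}

\begin{proof}
We may assume that $r_K=1$ and $r_Q=e^\tau$ with $\tau$ large. Fix a small $\eps>0$.

\smallskip\noindent{\bf Step 1: reduction to round annuli.} Let $g(\tau,\theta,\varphi)$ be the value of $G$ for the annulus $\{1<|w|<e^\tau\}$ with these marked points. We claim that
\begin{equation}\label{round}
|G(K,Q)-g(\tau,\theta,\varphi)|\le Ce^{-(9/4-\eps)\tau}\bigl(1/d(\theta)+1/d(\varphi)\bigr).
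\end{equation}

Let $\Phi$ map $Q\setminus K$ conformally onto $\{1<|w|<e^{\tau'}\}$, and put $\Phi_0(z)=k^{-1}(z)\,e^\tau f^{-1}(z)/z$. By Koebe's theorem, $e^\tau f^{-1}(z)/z=1+O(e^{-\tau})$ for bounded $z$, and $k^{-1}(z)/z=1+O(e^{-\tau})$ for $|z|\ge ce^\tau$. So the holomorphic function $\log(\Phi/\Phi_0)$ has real part $O(e^{-\tau})$ on $\partial K$, and $\tau'-\tau+O(e^{-\tau})$ on $\partial Q$. Its mean over $|w|=r$ does not depend on $r$. Hence $\tau'=\tau+O(e^{-\tau})$. After a rotation of $\Phi$, the function is also $O(e^{-\tau})$ on $|w|=2$ and on $|w|=e^{\tau'}/2$.

It follows that $\log(\Phi/k^{-1})=O(e^{-\tau})$ on $|w|=2$. This function is imaginary on $|w|=1$, so reflection and the maximum principle give the same bound there. The outer circle is treated in the same way. Thus $\Phi$ produces a round annulus whose nine parameters differ from $(\tau,\theta,\varphi)$ by at most $\Delta=Ce^{-\tau}$.

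We now estimate the effect of such a change on $g$, with $d$ the smallest gap on the circle concerned. Any change in the event requires four arms across the middle of the annulus. This has probability at most $Ce^{-(5/4-\eps/2)\tau}$, independently of the two boundary layers. We may assume $\Delta<d/10$. Moving a marked point by $\Delta$ matters only if an interface crosses the half-annulus around it from radius $\Delta$ to $d/2$. This has probability at most $C\Delta/d$.

To move a circle by $\Delta$, recolor $O(1/\Delta)$ boxes of size $\Delta$ along it, one at a time. A box at distance $r$ from the marked points matters only if two interfaces cross a half-annulus from radius $C\Delta$ to $r/2$. If $r<d/10$, one interface must also cross from radius $2r$ to $d/2$. By (P2), the total over the boxes is at most $C\Delta\log(1/\Delta)/d$. This proves~\eqref{round}.

\smallskip\noindent{\bf Step 2: exploring from $\partial Q$.} Explore the interface from the $j$-th marked point of $Q$ towards $0$. By (P1) and the locality of $\mathrm{SLE}_6$, it is a radial $\mathrm{SLE}_6$ until a marked point is disconnected from $0$, at which time our event fails. In the capacity parametrization, $\theta_j$ moves as $\sqrt6$ times a Brownian motion, and each other $\theta_k$ has velocity $\cot\frac{\theta_k-\theta_j}2$. By the Markov property, $G$ is a martingale. For times at most $1$ the curve cannot reach $K$, by Koebe's theorem.

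Explore the four interfaces in turn, for short equal times. As these times shrink, the angles converge to the diffusion with generator
\[
\mathcal A=\frac34\sum_j\partial_j^2+\frac14\sum_{j\ne k}\cot\frac{\theta_j-\theta_k}2\,\partial_j ,
\]
killed at the first collision. The domains converge to a Loewner chain $Q_t$ with $r_{Q_t}=e^{\tau-t}$. The function $G$ is continuous in $Q$, and by RSW it tends to $0$ uniformly as $d(\theta)\to0$. Hence, with $G=0$ after killing,
\begin{equation}\label{mart}
G(K,Q)=E\,G(K,Q_t),\qquad0\le t\le1 .
\end{equation}

The function $S=\sum_{j<k}|\sin\frac{\theta_k-\theta_j}2|$ is bounded and satisfies $\mathcal AS\ge c/d(\theta)-C$. Indeed, the derivative of $|\sin(x/2)|$ is Lipschitz apart from upward jumps. So a pair of angles at circular distance $x$ contributes at least $\frac14\cos^2(x/2)/\sin(x/2)-C$ to the drift. By It\^o's formula,
\begin{equation}\label{gap}
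E\int_0^1\frac{dt}{d(\theta_t)}\le C,
\end{equation}
where the integral stops at the killing time.

Let $v_\tau(\theta)$ be the value of $G(K,\cdot)$ for the disc of radius $e^\tau$ with angles $\theta$. Apply~\eqref{mart} to this disc and to $Q$, with the same diffusion, and average over $t\in[0,1]$. By~\eqref{round} and~\eqref{gap},
\begin{equation}\label{disc}
G(K,Q)=v_\tau(\theta)+O(e_\tau),\qquad e_\tau=e^{-(9/4-\eps)\tau}/d(\varphi),
\end{equation}
now uniformly in $\theta$. Let $P_t$ be the killed semigroup. Using~\eqref{mart} once more, we get
\begin{equation}\label{duhamel}
v_{\tau+t}=P_tv_\tau+O(e_\tau),\qquad0\le t\le1 .
\end{equation}

\smallskip\noindent{\bf Step 3: the spectrum of $P_t$.} Write $c_{jk}=\cot\frac{\theta_j-\theta_k}2$. The identity $c_{jk}c_{jl}+c_{kj}c_{kl}+c_{lj}c_{lk}=-1$ gives $\mathcal Ah=-\frac54h$. Thus $P_tu=e^{-5t/4}hP^h_t(u/h)$, where $P_t^h$ has generator
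\[
\frac34\sum_j\partial_j^2+\frac12\sum_{j\ne k}c_{jk}\,\partial_j .
\]
This is Dyson's circular Brownian motion with parameter $4/3$. It has no collisions, and its invariant density is proportional to $h^4$. The mean $\bar\theta_t$ is a Brownian motion of variance $3t/8$, independent of the relative positions $y=(\theta_j-\bar\theta)_j$.

On vectors $x$ with $\sum_jx_j=0$, the Jacobian of the drift has quadratic form
\[
-\frac14\sum_{j<k}\frac{(x_j-x_k)^2}{\sin^2\frac{\theta_j-\theta_k}2}\le-|x|^2 .
\]
The range of $y$ is bounded and convex. So two copies of $y$ driven by the same noise are within distance $Ce^{-t}$ at time $t$. They can be merged during the last unit of time by an additional drift of that size. By Girsanov's theorem, their laws at time $t\ge1$ are at $\chi^2$ distance $O(e^{-2t})$. By convexity of this distance, the density of $y_t$ with respect to the invariant law is $1+O(e^{-t})$ in $L^2$.

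For bounded $u$, the function $u/h$ has norm at most $C\|u\|_\infty$ in that space, for each value of $\bar\theta$. Its average over $y$ is a $\pi$-periodic function of $\bar\theta$, by the relabeling invariance. Under the Brownian motion $\bar\theta_t$, the Fourier mode $e^{ij\bar\theta}$ decays at rate $3j^2/16$. This rate is $3/4$ for $j=\pm2$, and at least $3$ for the higher even modes. Consequently,
\begin{equation}\label{spectrum}
P_tu=e^{-5t/4}\,\Pi_0(u)\,h+e^{-2t}\re\bigl(\Pi_2(u)\,he^{2i\bar\theta}\bigr)+O\bigl(e^{-9t/4}\|u\|_\infty\bigr),
\end{equation}
where $\Pi_0$ and $\Pi_2$ are bounded linear functionals. The functions $h$ and $he^{2i\bar\theta}$ are exact eigenfunctions.

\smallskip\noindent{\bf Step 4: conclusion.} Iterate~\eqref{duhamel} in unit steps, and apply~\eqref{spectrum} to the initial value and to each error term. Since $\sum_je^{2j}e_j\le C/d(\varphi)$, the coefficients of the two eigenfunctions converge. The remaining terms add up to $O(\tau e_\tau)$. With~\eqref{disc}, this proves the lemma with all constants multiplied by $1/d(\varphi)$.

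The inversion $z\mapsto1/z$ exchanges the roles of $K$ and $Q$. So~\eqref{mart} and~\eqref{gap} also hold for the exploration from $\partial K$. Apply the expansion to the resulting sets $K_t$, and average over the exploration and over $t\in[0,1]$. This removes the factor $1/d(\varphi)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{expansion}]
Work with $\T_\delta$ for small $\delta$. Follow the interfaces from the marked points of $K$ until they return to $K$ or reach $\partial B_{2^i}$. Let $I$ be the first $i\ge1$ for which at most four of them reach $\partial B_{2^i}$. When exactly four do, the filled explored set $K'$ has four marked points. Put $X=1_\pi-1_{\pi'}$, where $1_\pi$ indicates that the pairing $\pi$ joins the two blue arcs of $K'$ from inside. If fewer than four interfaces remain, put $X=0$.

In the same way, explore inwards from $\partial D$ to the squares $B_{L2^{-j}}$, until the first $j=J$ at which at most four interfaces remain. When four remain, we get a domain $Q'$ with four marked points. Let $Y$ be the change in $f$ when its two blue arcs are joined inside $Q'$, and put $Y=0$ otherwise. If $D$ has four marked points, we take $J=0$ and $Q'=D$. We define the two explorations using independent configurations; this gives the correct joint law for as long as they stay apart. By (P2),
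\[
P(I>i)\le C2^{-5i/2},\qquad P(J>j)\le C2^{-5j/2},
\]
and we have $r_{K'}\le C2^I$ and $r_{Q'}\ge cL2^{-J}$.

The event $2^{I+J}>L/10$ has probability $O(L^{-5/2}\log L)$. Outside it, the choice of inner pairing affects $f$ only if all four interfaces from $Q'$ end on $K'$. In that case it changes $f$ by $XY$. By (P1), the difference to be estimated is
\[
E\bigl[XY\,G(K',Q');\ 2^{I+J}\le L/10\bigr]+O(L^{-5/2}\log L)+o(1)
\]
as $\delta\to0$. Insert Lemma~\ref{four}. Its error term contributes at most $CE(2^{I+J}/L)^{17/8}=O(L^{-17/8})$, because $17/8<5/2$. Removing the restriction on $I+J$ from the two main terms costs $O(L^{-5/2}\log L)$.

By independence, the main terms then factor, with $a_j=E[Xa_j(K')]$ and $H_j=E[YH_j(Q')]$. These satisfy the stated bounds, and we take their limits along a common sequence $\delta\to0$. For the rotated square, $Y=1$, the angles are equally spaced, and $\bar\theta=\vartheta+\pi/2$. This gives the stated values of $H_0$ and $H_2$.
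\end{proof}

\end{document}
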